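\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\SO}{\mathrm{SO}_2}
\newcommand{\eps}{\varepsilon}

\title{Arithmetic Eigenstate Thermalization for Flat Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
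We study Hecke--Maass eigensections, with eigenvalue $\lambda$, of arithmetic unitary flat bundles of rank $n$ over a compact arithmetic surface. We prove quantum unique ergodicity uniformly over \emph{all} matrix-valued observables of bounded $C^1$ norm, in the range $n\leqslant\lambda^{1/2-\eps}$. The exponent $1/2$ is optimal. We also show that the entanglement entropy between position and spin follows the Page curve to leading order, for all $n$ and $\lambda$. The proofs are unconditional and do not use measure rigidity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

If the geodesic flow of a closed manifold is ergodic, almost all Laplace eigenfunctions equidistribute \cite{Sh}. The \emph{quantum unique ergodicity} (QUE) conjecture \cite{RS} predicts that in negative curvature there are no exceptions. For Hecke--Maass forms on arithmetic surfaces it is a theorem of Lindenstrauss \cite{Li06}, completed in the noncompact case by Soundararajan \cite{So} and extended to number fields by Shem-Tov--Silberman \cite{SS}. Logarithmic rates on the modular surface were obtained very recently \cite{Eff,Zenz}.

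For a particle with spin, states are sections of a vector bundle and observables are matrix-valued. Quantum ergodicity for a fixed spin goes back to Bolte--Glaser \cite{BG}. M.~Ma--Q.~Ma \cite{MM} proved a version that is uniform over a series of flat bundles $F_p$ of growing rank, see also \cite{BMR}. On arithmetic surfaces, Q.~Ma \cite{Ma} proved two QUE theorems for the bundles $F_p$ of spin $p/2$. In the first, $p$ is fixed and the observable is any section of $\End F_p$. In the second, $p$ is arbitrary, but the observable is the Toeplitz operator of one fixed function on a sphere bundle.

Such Toeplitz operators commute in the limit $p\to\infty$, so they measure only the classical direction of the spin. They form a very small part of the algebra $\End F_p$ of dimension $(p+1)^2$. The problem of choosing observables on varying bundles is raised in \cite[\S\,1.2]{Ma}, and the most demanding choice is to allow all of them. QUE then says that the spin is locally in the maximally mixed state. This is the subsystem form \cite{DLL} of the \emph{eigenstate thermalization hypothesis} \cite{De,Sr}, with the orbital motion as heat bath. We determine the exponent at which it stops being true.

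\subsection{Main results}

\subsubsection{Geometric and analytic setup}

Let $L$ be a totally real field of degree $d\geqslant2$, and $D$ a quaternion algebra over $L$ that splits at exactly one real place. The norm one group of $D\otimes_{\mathbb Q}\R$ is $G\times K$, where
\[
G=\mathrm{SL}_2(\R),\qquad K=\mathrm{SU}_2^{\,d-1}.
\]
Fix a torsion-free congruence subgroup $\Gamma$ of the norm one group of $D$, and put $X=\Gamma\backslash\mathbb H^2$. Each irreducible unitary representation $(\rho,V)$ of $K$ gives a flat bundle
\[
F_V=\Gamma\backslash(\mathbb H^2\times V),\qquad n=\dim V .
\]
The bundle $F_p$ of \cite{Ma} comes from $\mathrm{Sym}^p(\mathbb C^2)$ on one factor of $K$. A \emph{Hecke--Maass form} is a section $u$ of $F_V$ with $\|u\|_{L^2}=1$ and $\Delta u=\lambda u$, which is an eigensection of the Hecke operators $T_{\wp^2}$ of \cite[\S\,5.3]{Ma} for all but finitely many primes $\wp$.

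For a section $A$ of $\End F_V$, we define $\|A\|_{C^1}$ using the operator norm and the flat connection, and we set
\[
\av(A)=\frac1{n\Vol(X)}\int_X\Tr A .
\]

\subsubsection{Arithmetic QUE for all observables}

Our main result is the following. Theorem \ref{t:full} is the version with momentum variables.

\begin{theo}\label{t:main}
For every $\eps,\delta>0$ there is $\lambda_0$ with the following property. For every $V$, every Hecke--Maass form $u$ of $F_V$ with
\[
\lambda\geqslant\lambda_0,\qquad n\leqslant\lambda^{1/2-\eps},
\]
and every $A\in C^1(X,\End F_V)$, we have
\begin{equation}\label{e:main}
\big|\langle Au,u\rangle_{L^2}-\av(A)\big|\leqslant\delta\,\|A\|_{C^1}.
\end{equation}
\end{theo}

The observable may depend on $u$. To restate this, view $u$ as a $V$-valued function on $\mathbb H^2$ and form the \emph{local density matrix}
\begin{equation}\label{e:rho}
\varrho_u(x)=\frac{\Vol(X)}{\Vol B(x,1)}\int_{B(x,1)}u(x')u(x')^*\,dx'\in\End V .
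\end{equation}
In the range of Theorem \ref{t:main}, $\varrho_u(x)-n^{-1}\mathrm{Id}$ tends to zero in \emph{trace norm}, uniformly in $x$. The same holds for balls of any fixed radius.

The range is optimal up to $\eps$. Beyond it, thermalization fails for every eigensection, and as badly as it can.

\begin{theo}\label{t:sharp}
There is $C>0$ such that for every $V$ and every normalized Laplace eigensection $u$ of $F_V$ with $\lambda\geqslant2$, there is a section $A$ of $\End F_V$ with $0\leqslant A\leqslant1$, $\|A\|_{C^1}\leqslant C$ and
\[
\langle Au,u\rangle_{L^2}-\av(A)\geqslant1-C\big(\lambda^{1/2}/n\big)^{1/2}.
\]
\end{theo}

\subsubsection{The Page curve}

The mean entanglement entropy between position and spin is
\[
S(u)=-\frac1{\Vol(X)}\int_X\Tr\big[\varrho_u\log\varrho_u\big].
\]
A unit ball carries about $\lambda^{1/2}$ modes of eigenvalue $\lambda$. By Page's formula \cite{Pa}, a \emph{random} state in $\mathbb C^n\otimes\mathbb C^{m}$ has entanglement entropy $\log\min(n,m)+O(1)$. Every Hecke--Maass form obeys this law to leading order.

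\begin{theo}\label{t:page}
Uniformly over all $V$ and all Hecke--Maass forms of $F_V$ with $\lambda\geqslant2$,
\[
S(u)=\log\min\big(n,\lambda^{1/2}\big)+o\big(\log(n\lambda)\big)\qquad\text{as }n\lambda\to\infty .
\]
\end{theo}

\subsection{Main techniques}

Measure rigidity classifies measures on a fixed space. It gives \eqref{e:main} for each fixed $n$, and hence for $n$ growing at some unspecified slow rate. We know of no earlier result in which $n$ is a power of $\lambda$. We argue differently, and even the known case $n=1$ is not used.

\subsubsection{Hecke domination}

We assemble $n$ orthogonal microlocal lifts of $u$ into a square matrix $\Phi$. There is room for them as long as $n\leqslant\lambda^{1/2-\eps}$. The Hecke eigenvalue equations force the two operator moduli $|\Phi|$ and $|\Phi^*|$ to correlate with their Hecke translates, at all primes up to a small power of $\lambda$. By the log-free zero density theorem of Thorner--Zaman \cite{TZ}, only \emph{boundedly many} cuspidal representations have such a bias. So any strong concentration of $\Phi\Phi^*$ is dominated by a function $\Psi$ lying in boundedly many irreducible representations.

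\subsubsection{Removing the exceptional representations}

Concentration in the spin variable would produce entropy at many scales in $K$, whereas $\Psi$ has only boundedly many spins. Concentration along the geodesic flow is excluded by the Casimir equation, which makes $\Psi\Psi^*$ almost invariant in a direction transverse to the flow. Together with a matrix large deviation bound, this gives an ergodic theorem for Hecke eigenfunctions, Theorem \ref{t:erg}, from which Theorem \ref{t:main} follows.

Several ingredients have a history. Our amplifier uses $\wp$ and $\wp^2$ as in \cite{IS}, and the positivity of Hecke operators also underlies \cite{BL}. We use zero density estimates in the spirit of \cite{ST}. The two-sided normalization of matrices is that of the noncommutative Khintchine inequality \cite{LP}. Summing entropy over scales is familiar from \cite{Ho}, and large deviations over logarithmic times entered the subject in \cite{An}. The microlocal lift is that of \cite{Ze,Wo,Li01}.

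\subsection{Organization of the paper}

In \S\,\ref{s:2}, we set up matrix-valued automorphic functions. In \S\,\ref{s:3}, we deduce the main results from three estimates that are proved afterwards. In \S\,\ref{s:4}, we construct the matrix microlocal lift. In \S\,\ref{s:5}, we prove Hecke domination. In \S\,\ref{s:6}, we rule out concentration in the spin variable. In \S\,\ref{s:7}, we prove the ergodic theorem.

\subsection{Notation}

Constants $C,c>0$ may depend on $\Gamma$ and on the indicated parameters, but never on $V$. Inequalities between Hermitian matrices are meant in the operator order, and $a_+$ is the positive part of $a$. We put
\[
H=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
N_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
N_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},
\]
as well as $H'=\frac12(N_++N_-)$, $W=\frac12(N_+-N_-)$ and $g_t=e^{tH}$. The Casimir element is
\begin{equation}\label{e:cas}
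\cC=H^2+H'^2-W^2=H^2+H+N_-N_+ .
\end{equation}
We write $R(g)$ for right translation, $R(\nu)=\int R(g)\,d\nu(g)$, and $a_t=R(g_t)a$. Then $N_\pm(a_t)=e^{\mp t}(N_\pm a)_t$.

\section{Matrix-Valued Automorphic Functions}\label{s:2}

This section fixes the framework. In \S\,\ref{s:2.1}, we pass to an adelic quotient and list the standard facts that we need. In \S\,\ref{s:2.2}, we define admissible functions. In \S\,\ref{s:2.3}, we study their moduli.

\subsection{An adelic quotient}\label{s:2.1}

Choose a maximal order of $D$ and an ideal $\mathfrak n$ such that $\Gamma$ contains the principal congruence subgroup of level $\mathfrak n$. By Chevalley's theorem \cite{Ch}, there is $\mathfrak n'\subset\mathfrak n$ such that every unit $\equiv1\bmod\mathfrak n'$ of $L$ is the square of a totally positive unit $\equiv1\bmod\mathfrak n$. Let $K_f\subset D^\times_{\mathbb A_f}$ be the principal congruence subgroup of level $\mathfrak n'$, and $\Sigma$ the set of primes that divide $\mathfrak n'$ or ramify in $D$. The space
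\[
Y=D^\times\backslash D^\times_{\mathbb A}/\R_{>0}^dK_f
\]
is compact and consists of finitely many $G\times K$-orbits. Every element of $D^\times\cap K_f$ is an element of $\Gamma$ times a totally positive unit. So the orbit of the identity is $Y^0=\Gamma'\backslash(G\times K)$, with $\Gamma'$ of finite index in $\Gamma$. We normalize the Haar measure by $\Vol(Y^0)=1$.

We lift a section $u$ and an endomorphism $A$ to the functions $\rho(k)^{-1}u(gi)$ and $\rho(k)^{-1}A(gi)\rho(k)$ on $Y^0$, extended by zero to $Y$. For $V$-valued functions we write $(u,u')=\int_Y\langle u,u'\rangle_V$, and we rescale the lift of an eigensection so that $(u,u)=1$. It satisfies $Wu=0$ and $\cC u=-\lambda u$.

Let $\nabla$ denote the derivatives along a basis of the Lie algebra of $G\times K$. We use the following facts.

\smallskip\noindent\textbf{(F1)} We have $L^2(Y)=\bigoplus_\sigma L^2(Y)_\sigma$, a sum over automorphic representations of $D^\times_{\mathbb A}$. On $L^2(Y)_\sigma$, the operator $\cC$ is a scalar $-\mu_\sigma$, the nonnegative Casimir of $K$ is a scalar $\Lambda_\sigma^2$, and $(|\mu_\sigma|+\Lambda_\sigma^2)\|f\|^2\leqslant C\|\nabla f\|^2$. The one-dimensional $\sigma$ span the locally constant functions, and $\Pi_0$ denotes the projection onto these.

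\smallskip\noindent\textbf{(F2)} For $\wp\notin\Sigma$, let $t_\wp$ and $t_{\wp^2}$ be the $\mathrm{GL}_2$ Hecke operators of determinant $\wp$ and $\wp^2$, divided by $N\wp^{1/2}$ and $N\wp$. They are sums of translations with positive coefficients of total size $O(N\wp)$. Their eigenvalues satisfy $|\lambda_\sigma(\wp)^2-\lambda_\sigma(\wp^2)|=1$, whence
\begin{equation}\label{e:amp}
|\lambda_\sigma(\wp)|+|\lambda_\sigma(\wp^2)|\geqslant1 .
\end{equation}

\noindent\textbf{(F3)} An infinite-dimensional $\sigma$ transfers to a cuspidal representation of $\mathrm{GL}_2$ \cite{JL}, and it has an adjoint lift $\Ad\sigma$ on $\mathrm{GL}_3$ \cite{GJ}. The cuspidal constituents of $\Ad\sigma$ are nontrivial quadratic characters unramified outside $\Sigma$, and at most one representation of degree $2$ or $3$, which then determines $\Ad\sigma$. Since $K_f$ is fixed, all these representations have analytic conductor at most $(2+|\mu_\sigma|+\Lambda_\sigma)^C$. If $\Ad\sigma$ and $\Ad\sigma'$ agree at almost all primes, then $\sigma'=\sigma\otimes\chi$ \cite[Theorem 4.1.2]{Ra}. Here $\chi$ is unramified outside $\Sigma$, and $\chi^2$ is a quotient of central characters, so $\chi$ has bounded order. Hence at most $C$ of the $\sigma$ share an adjoint lift.

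\smallskip\noindent\textbf{(F4)} The bounds towards Selberg's conjecture in \cite{GJ} and the estimates of \cite{CHH} give $\gamma\in(0,1)$ such that, whenever $\Pi_0f=0$ and $g\in G$,
\begin{equation}\label{e:mix}
|\langle R(g)f,f\rangle|\leqslant C\|g\|^{-\gamma}\big(\|f\|^2+\|Wf\|^2\big).
\end{equation}
In particular, there is a compact set $G_0\subset G$ such that for all $f\in L^2(Y)$,
\begin{equation}\label{e:gap}
\|f-\Pi_0f\|\leqslant C\sup_{g\in G_0}\|R(g)f-f\| .
\end{equation}

\begin{lemma}\label{l:comp}
A Hecke--Maass form with $\lambda>0$ has nonzero components in at most $C$ of the spaces $L^2(Y)_\sigma\otimes V$.
\end{lemma}

\begin{proof}
The Hecke operator attached to $\mathrm{diag}(\varpi_\wp,\varpi_\wp^{-1})$ preserves each component of $Y$, and by strong approximation it induces $T_{\wp^2}$ on $Y^0$. Its eigenvalue on $\sigma$ is $N\wp\cdot\lambda_{\Ad\sigma}(\wp)-1$, which determines $\Ad\sigma$ at $\wp$. Now apply (F3).
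\end{proof}

\subsection{Admissible functions}\label{s:2.2}

Let $\Omega$ be a separable Hilbert space and $n_0>0$. For operator-valued functions on $Y$ we put
\[
\tau(a)=\frac1{n_0}\int_Y\Tr a,\qquad
\langle\Phi,\Phi'\rangle=\tau(\Phi\Phi'^*),\qquad \|a\|_1=\tau(|a|),
\]
where $|a|=(a^*a)^{1/2}$, and $\|\Phi\|^2=\langle\Phi,\Phi\rangle$. We take $n_0=n$, so that $\tau(1)=\Vol(Y)$, except in \S\,\ref{s:3.3}. The results of \S\S\,\ref{s:5}--\ref{s:6} hold for every $n_0$.

A \emph{test function} is a bounded function $a\colon Y\to\End V$ that is smooth along $G$-orbits. Its norm $\|a\|_{C^k}$ is the supremum of the operator norms of its $G$-derivatives of order at most $k$.

\begin{defi}
A function $\Phi\colon Y\to\Hom(\Omega,V)$ is \emph{$Q$-admissible} if its matrix entries lie in a single space $L^2(Y)_\sigma$ and
\begin{equation}\label{e:adm}
\int_Y\Phi\Phi^*\leqslant1,\qquad\int_Y\Phi^*\Phi\leqslant1,\qquad\|\Phi\|\leqslant1,\qquad\|\nabla\Phi\|\leqslant Q .
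\end{equation}
\end{defi}

Operators on $L^2(Y)$ act entrywise. A contraction preserves the first three conditions in \eqref{e:adm}, as one sees by applying it to $v^*\Phi$ and $\Phi\xi$ for $v\in V$ and $\xi\in\Omega$.

The symbol $o(1)$ refers to $Q\to\infty$ with the other named parameters fixed. It is always \emph{uniform} in $V$, $\Omega$, $n_0$, the admissible function, and the test functions obeying the stated bounds. By renaming $Q$, all statements extend to $Q^C$-admissible functions.

\subsection{Moduli and dilations}\label{s:2.3}

The second inequality below is due to Araki--Yamagami \cite{AY}.

\begin{lemma}\label{l:mod}
For $A,B\in\Hom(\Omega,V)$,
\begin{gather}
|\Tr AB^*|^2\leqslant\Tr\big(|A||B|\big)\,\Tr\big(|A^*||B^*|\big),\label{e:kato}\\
\big\||A|-|B|\big\|_{\mathrm{HS}}^2+\big\||A^*|-|B^*|\big\|_{\mathrm{HS}}^2\leqslant2\|A-B\|^2_{\mathrm{HS}}.\label{e:ay}
\end{gather}
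\end{lemma}

\begin{proof}
Take singular value decompositions $A=\sum a_ie_if_i^*$ and $B=\sum b_je_j'f_j'^*$. Then $|\Tr AB^*|\leqslant\sum a_ib_j|\langle e_i,e_j'\rangle||\langle f_i,f_j'\rangle|$, and Cauchy--Schwarz gives \eqref{e:kato}. Expanding the squares in \eqref{e:ay} reduces it to \eqref{e:kato}.
\end{proof}

Let $\nu$ be a compactly supported probability measure on $G\times K$. The \emph{dilation} of $\Phi$ is
\[
\Phi_\nu(y)\colon L^2(\nu;\Omega)\to V,\qquad\xi\mapsto\int\Phi(yg)\xi(g)\,d\nu(g).
\]

\begin{lemma}\label{l:dil}
If $\Phi$ is $Q$-admissible, then $\Phi_\nu$ is $CQ$-admissible, with $C$ depending only on a compact set containing the support of $\nu$, and
\[
\Phi_\nu\Phi_\nu^*=R(\nu)(\Phi\Phi^*).
\]
Suppose that $\nu=\phi^2\,dh$, where $dh$ is the Haar measure of a closed subgroup and $\phi$ is smooth. Then for $Z$ in the Lie algebra of this subgroup,
\[
\big\|Z|\Phi_\nu^*|\big\|\leqslant\sqrt2\,\big\|\partial_t|_{t=0}\,\phi(e^{-tZ}\,\cdot)\big\|_{L^2(dh)} .
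\]
\end{lemma}

\begin{proof}
The formula for $\Phi_\nu\Phi_\nu^*$ is immediate, and it gives the first and third bounds in \eqref{e:adm}. The second follows from Minkowski's inequality, and the fourth from $ZR(g)=R(g)\Ad(g^{-1})Z$. For $h_0$ in the subgroup, $|\Phi_\nu^*|(yh_0)=|A^*|$, where $A$ is the operator $\xi\mapsto\int\phi(h_0^{-1}h)\Phi(yh)\xi(h)\,dh$ on $L^2(dh;\Omega)$. The last assertion now follows from \eqref{e:ay}.
\end{proof}

\section{Arithmetic Thermalization}\label{s:3}

In this section we prove the main results. In \S\,\ref{s:3.1}, we state the three estimates on which they rest. In \S\,\ref{s:3.2}, we prove Theorem \ref{t:main}. In \S\,\ref{s:3.3}, we prove Theorems \ref{t:sharp} and \ref{t:page}. In \S\,\ref{s:3.4}, we comment on their scope.

\subsection{Three estimates}\label{s:3.1}

Let $u$ be a normalized eigensection with $\lambda=r^2+\frac14$ and $r\geqslant1$. Put $E^\pm=H\pm iH'$. The standard basis of the principal series gives orthonormal $V$-valued functions $(u_m)_{m\in\mathbb Z}$ with
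\begin{equation}\label{e:um}
u_0=u,\qquad Wu_m=imu_m,\qquad E^\pm u_m=\big(ir+\tfrac12\pm m\big)u_{m\pm1}.
\end{equation}
They are $K$-equivariant, so $\int_Yu_mu_m^*=n^{-1}\mathrm{Id}$ by Schur's lemma. Also $\|\nabla u_m\|_{L^2}\leqslant C(r+|m|+n)$. The \emph{microlocal lift} of $u$ is the functional
\[
\omega_u(a)=\sum_{m\in\mathbb Z}(au_m,u).
\]
If $a$ is the lift of a section $A$ on $X$, then $\omega_u(a)=\langle Au,u\rangle_{L^2}$.

\begin{prop}\label{p:lift}
We have $|\omega_u(Ha)|\leqslant Cr^{-1}\|a\|_{C^4}$. If $0<\eps<1$ and $n\leqslant r^{1-\eps}$, there is $\Phi\colon Y\to\Hom(\mathbb C^n,V)$, whose columns are orthonormal linear combinations of the $u_m$ with $0\leqslant m\leqslant2r$, such that
\[
\big|\langle a_t\Phi,\Phi\rangle-\omega_u(a)\big|\leqslant Cr^{-\eps/10}\|a\|_{C^4}\qquad\text{for }|t|\leqslant\tfrac{\eps}{10}\log r .
\]
\end{prop}

\begin{prop}\label{p:nc}
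Fix $\kappa>0$ and a probability measure $\nu$ on $G$ with bounded, compactly supported density. For every $n_0>0$ and every $Q$-admissible $\Phi$,
\[
\tau\big((R(\nu)(\Phi\Phi^*)-Q^\kappa)_+\big)=o(1).
\]
\end{prop}

Write $M_Ta=\frac1T\int_0^Ta_t\,dt$ for the ergodic average of a test function.

\begin{theo}\label{t:erg}
Fix $\theta>0$ and put $T=\theta\log Q$. Let $a=N_+b$ or $a=N_-b$, where $b$ is a Hermitian test function with $\|b\|_{C^2}\leqslant1$. Then for every $Q$-admissible $\Phi$,
\[
\|(M_Ta)\Phi\|=o(1).
\]
\end{theo}

These are proved in \S\,\ref{s:4}, \S\,\ref{s:6} and \S\,\ref{s:7}, respectively.

\subsection{QUE for all observables}\label{s:3.2}

\begin{theo}\label{t:full}
Fix $\eps\in(0,1)$. As $r\to\infty$, uniformly over all Hecke--Maass forms with $n\leqslant r^{1-\eps}$ and all test functions with $\|a\|_{C^4}\leqslant1$,
\[
\omega_u(a)=\frac1n\int_{Y^0}\Tr a+o(1).
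\]
\end{theo}

\begin{proof}
Let $\Phi$ be given by Proposition \ref{p:lift}, and put $Q=r^2$ and $T=\frac\eps{10}\log r$. We have $\int\Phi^*\Phi=1$, and $\int\Phi\Phi^*=1$ by Schur's lemma. By Lemma \ref{l:comp}, $\Phi$ is a sum of at most $C$ functions that are $Q$-admissible when $r$ is large.

Let $\|b\|_{C^5}\leqslant1$. Proposition \ref{p:lift} and Theorem \ref{t:erg}, applied to the Hermitian and anti-Hermitian parts of $b$, give
\[
\langle(N_\pm b)\Phi,\Phi\rangle=\big\langle(M_TN_\pm b)\Phi,\Phi\big\rangle+o(1)=o(1).
\]
Proposition \ref{p:lift} also gives $\langle(Hb)\Phi,\Phi\rangle=o(1)$. Hence
\begin{equation}\label{e:inv}
\tau\big((Zb)\,\Phi\Phi^*\big)=o(1)\qquad\text{for }Z\in\{H,N_+,N_-\}.
\end{equation}

Fix a smooth probability measure $\nu$ supported in the $\beta$-neighborhood of the identity in $G$, and put $\varrho=R(\nu)(\Phi\Phi^*)$. For $Z$ as in \eqref{e:inv}, we can write $ZR(\nu)=\sum_iR(\phi_i)Z_i$, with $\phi_i\in C_c^\infty(G)$ and $Z_i\in\{H,N_\pm\}$. So for every measurable $b$ with $\|b\|_\infty\leqslant1$,
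\[
\tau(b\,Z\varrho)=-\sum_i\tau\big((Z_ib_i)\,\Phi\Phi^*\big),\qquad b_i=\int\phi_i(g)R(g^{-1})b\,dg .
\]
Since $\|b_i\|_{C^5}\leqslant C_\nu$, \eqref{e:inv} yields $\|Z\varrho\|_1=o(1)$. The Powers--St{\o}rmer inequality \cite{PS} then gives
\[
\|R(g)\sqrt\varrho-\sqrt\varrho\|^2\leqslant\|R(g)\varrho-\varrho\|_1=o(1)\qquad(g\in G_0).
\]
By \eqref{e:gap}, $\|\sqrt\varrho-\Pi_0\sqrt\varrho\|=o(1)$. So $\varrho$ is within $o(1)$ of a locally constant function in the norm $\|\cdot\|_1$, and therefore $\|\varrho-\Pi_0\varrho\|_1=o(1)$. But $\Pi_0\varrho$ is the identity on $Y^0$ and zero elsewhere. Thus
\[
\omega_u(a)=\tau(a\,\Phi\Phi^*)+o(1)=\tau(a\varrho)+O(\beta)+o(1)=\frac1n\int_{Y^0}\Tr a+O(\beta)+o(1),
\]
and $\beta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\|A\|_{C^1}\leqslant1$. Convolution with a smooth radial kernel of radius $\beta$ changes $A$ by $O(\beta)$ in the supremum norm, and the result has $C^4$ norm at most $C_\beta$. Apply Theorem \ref{t:full} and let $\beta\to0$.
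\end{proof}

To obtain the trace norm statement after \eqref{e:rho}, apply \eqref{e:main} to the $\Gamma$-periodization of $\chi A_0$. Here $A_0\in\End V$ is any contraction and $\chi$ is a smooth approximation to the indicator of the ball. The mass near the boundary of the ball is small by the case $A_0=1$.

\subsection{Sharpness and the Page curve}\label{s:3.3}

Let $\nu$ be a bi-$\SO$-invariant probability measure on $G$ with bounded, compactly supported density. Expand $R(g)u=\sum_m\alpha_m(g)u_m$ and put $\beta_m=\int|\alpha_m|^2d\nu$. The functions $\alpha_m$ are orthogonal in $L^2(\nu)$, so
\begin{equation}\label{e:beta}
R(\nu)(uu^*)=\sum_m\beta_m\,u_mu_m^* .
\end{equation}
Moreover,
\begin{equation}\label{e:beta2}
\sum_m\beta_m=1,\qquad\sum_mm^2\beta_m\leqslant Cr^2,\qquad\sum_m\beta_m^2\leqslant C/r .
\end{equation}
Indeed, the second sum is $\int\|WR(g)u\|_{L^2}^2\,d\nu$. The third is $\iint|(R(g)u,R(g')u)|^2\,d\nu\,d\nu$, and the spherical function at bounded distance $t$ is $O((1+rt)^{-1/2})$.

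\begin{proof}[Proof of Theorem \ref{t:sharp}]
We may assume $n\geqslant r$. Take $\nu$ smooth and $M=\sqrt{nr}$. Let $\Pi(y)$ be the orthogonal projection onto the span of the $u_m(y)$ with $|m|\leqslant M$. It is a measurable section of $\End F_V$ over $X$. Then $A=R(\nu)\Pi$ satisfies $0\leqslant A\leqslant1$, $\|A\|_{C^1}\leqslant C$ and $\av(A)\leqslant(2M+1)/n$. Since $\nu$ is symmetric, \eqref{e:beta} and \eqref{e:beta2} give
\[
\langle Au,u\rangle_{L^2}\geqslant\sum_{|m|\leqslant M}\beta_m\geqslant1-Cr/n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:page}]
Let $\nu$ and $\nu'$ be uniform on the balls of radius $1$ and $2$. The lift of $\varrho_u$ is then \eqref{e:beta}. Jensen's inequality gives $S(u)\leqslant\log n$. Operator monotonicity of the logarithm, Jensen's inequality and \eqref{e:beta2} give
\[
S(u)\leqslant-\sum_m\int_Y\beta_m|u_m|^2\log\big(\beta_m|u_m|^2\big)\leqslant-\sum_m\beta_m\log\beta_m\leqslant\log r+C .
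\]

For the lower bound, fix $J\geqslant1$ and $\kappa>0$. Let $I$ be the set of $m$ with $|m|\leqslant Jr$ and $\beta_m\leqslant J/r$. By \eqref{e:beta2}, $\sum_{m\notin I}\beta_m\leqslant C/J$. Put $n_0=\min(n,r/J)$ and $Q=(nr)^2$, and let $\Phi$ have columns $(n_0\beta_m)^{1/2}u_m$, $m\in I$. For large $nr$, it satisfies \eqref{e:adm}, and it is a sum of at most $C$ admissible functions.

Since $\nu\leqslant C\,\nu'*\nu$, we have $\varrho_u\leqslant CR(\nu')\varrho_u$. Proposition \ref{p:nc}, applied to each summand of $\Phi$, therefore gives
\[
\varrho_u\leqslant CQ^\kappa/n_0+\Upsilon,\qquad\Upsilon\geqslant0,\quad\int_Y\Tr\Upsilon\leqslant C/J+o(1).
\]
So the eigenvalues of $\varrho_u$ above $2CQ^\kappa/n_0$ carry total mass at most $2\int\Tr\Upsilon$. All eigenvalues of $\varrho_u$ are bounded by a constant. It follows that
\[
S(u)\geqslant\log n_0-\big(C/J+2\kappa+o(1)\big)\log(nr).
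\]
Now let $J\to\infty$ and $\kappa\to0$.
\end{proof}

\subsection{Scope of the results}\label{s:3.4}

Theorem \ref{t:main} gives no rate of convergence, and the window between $\lambda^{1/2-o(1)}$ and $C\lambda^{1/2}$ remains open. The Toeplitz theorem of \cite{Ma} holds for all $p$, so it is not contained in Theorem \ref{t:main}. By Theorem \ref{t:sharp}, it cannot be extended to all observables. Finally, our proof needs the Hecke operators at primes as large as a small power of $\lambda$.

\section{Microlocal Lifts}\label{s:4}

In this section we prove Proposition \ref{p:lift}. In \S\,\ref{s:4.1}, we show that $\omega_u$ is almost invariant. In \S\,\ref{s:4.2}, we construct $\Phi$. The computations are the classical ones \cite{Ze,Wo,Li01}, see also \cite[\S\,4]{Ma}.

\subsection{Geodesic invariance}\label{s:4.1}

Put $c(m,m')=(au_m,u_{m'})$. Integrating by parts in $W$ gives
\begin{equation}\label{e:dec}
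|c(m,m')|\leqslant C_k(1+|m-m'|)^{-k}\|a\|_{C^k}.
\end{equation}
In particular, $|\omega_u(a)|\leqslant C\|a\|_{C^2}$.

By \eqref{e:um}, the distribution $U=\sum_mu_m$ satisfies $HU=(ir-\frac12)U$ and $H'U=-WU$. So \eqref{e:cas} and the Leibniz rule give
\[
\cC(aU)=(\cC a)U-\lambda aU+(2ir-1)(Ha)U-2(N_+a)WU .
\]
Pair this with $u$, and use $\cC u=-\lambda u$ and $Wu=0$. We obtain
\[
(2ir-1)\,\omega_u(Ha)=-\omega_u(\cC a)-2\,\omega_u(WN_+a),
\]
which proves the first assertion. Since $\|a_t\|_{C^4}\leqslant Ce^{4|t|}\|a\|_{C^4}$, we also get
\begin{equation}\label{e:flow}
|\omega_u(a_t)-\omega_u(a)|\leqslant Cr^{-1}e^{4|t|}\|a\|_{C^4}.
\end{equation}

\subsection{Orthogonal lifts}\label{s:4.2}

Integrating by parts in $E^+$ gives
\[
\big(ir-\tfrac12+m\big)c(m,m')=\big(ir-\tfrac12+m'\big)c(m-1,m'-1)-\big((E^+a)u_{m-1},u_{m'}\big).
\]
Using \eqref{e:dec} and iterating, we find for $m'\geqslant0$ that
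\[
|c(m,m')-c(m-m',0)|\leqslant C\,\frac{m'}r\,(1+|m-m'|)^{-3}\|a\|_{C^4}.
\]
Let $N=\lceil r^{\eps/2}\rceil$, and let $\Phi$ have the orthonormal columns
\[
s_j=N^{-1/2}\sum_{jN\leqslant m<(j+1)N}u_m,\qquad0\leqslant j<n .
\]
Then
\[
(as_j,s_j)=\sum_{|l|<N}\Big(1-\frac{|l|}N\Big)c(l,0)+O\Big(\frac{nN}r\|a\|_{C^4}\Big)=\omega_u(a)+O\big(r^{-\eps/2}\|a\|_{C^4}\big).
\]
The average of the left side over $j$ is $\langle a\Phi,\Phi\rangle$. Replacing $a$ by $a_t$ and using \eqref{e:flow} completes the proof.\qed

\section{Hecke Domination}\label{s:5}

This section contains the arithmetic input. In \S\,\ref{s:5.1}, we show that a positive Hecke amplifier is small on all but boundedly many cuspidal representations. In \S\,\ref{s:5.2}, we use it to dominate admissible functions.

\subsection{Exceptional representations}\label{s:5.1}

Fix $\kappa\in(0,1)$ and put $P=Q^{\kappa/5}$. Choose a nonnegative $w\in C_c^\infty(1,2)$ with $\int w=2$, and define
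\[
w_\wp=\frac{\log N\wp}{N\wp\,\log P}\,w\Big(\frac{\log N\wp}{\log P}\Big),\qquad
\cA=\sum_\wp w_\wp\,(t_\wp+t_{\wp^2}).
\]
For large $Q$ we have $1\leqslant\sum w_\wp\leqslant3$. By (F2), $\cA$ has norm at most $CP^2$ on $L^2$ and on $L^\infty$. Let $\widehat\cA(\sigma)$ be its eigenvalue on $\sigma$. Let $\mathcal F$ be the set of infinite-dimensional $\sigma$ with trivial central character and $|\mu_\sigma|+\Lambda_\sigma^2\leqslant Q^4$.

We use the following result of Thorner--Zaman \cite[Theorem 1.2]{TZ}. Consider the cuspidal representations $\pi$ of $\mathrm{GL}_k(\mathbb A_L)$ with analytic conductor $C(\pi)\leqslant Q'$ and with unitary central character trivial on the diagonal positive reals. For $0\leqslant\alpha\leqslant1$,
\begin{equation}\label{e:tz}
\sum_\pi\#\big\{\zeta: L(\zeta,\pi)=0,\ \operatorname{Re}\zeta>\alpha,\ |\operatorname{Im}\zeta|\leqslant1\big\}\leqslant C_k\,Q'^{\,10^7k^4(1-\alpha)} .
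\end{equation}

\begin{lemma}\label{l:exc}
There is $B_0=B_0(\kappa)$ such that $|\widehat\cA(\sigma)|\leqslant B_0$ for all $\sigma\in\mathcal F$. For each $\eta>0$ and all large $Q$, at most $C_{\kappa,\eta}$ elements of $\mathcal F$ satisfy $|\widehat\cA(\sigma)|\geqslant\eta$.
\end{lemma}

\begin{proof}
Let $\pi\neq1$ be as in \eqref{e:tz}, with $k\leqslant3$ and $C(\pi)\leqslant Q^C$. Put $s(\pi)=\sum w_\wp\lambda_\pi(\wp)$ and $\widehat w(z)=\int w(t)e^{zt}dt$. The Satake parameters of $\pi$ have size at most $N\wp^{2/5}$ (\cite{LRS}, see \cite[\S\,2]{TZ}), so higher prime powers are negligible in the explicit formula. This gives
\[
s(\pi)=-\sum_\zeta\widehat w(z_\zeta)+o(1),\qquad z_\zeta=(\zeta-1)\log P,
\]
where $\zeta$ runs over the nontrivial zeros of $L(s,\pi)$. We have $|\widehat w(z)|\leqslant C(1+|z|)^{-3}$ for $\operatorname{Re}z\leqslant0$.

Linnik's lemma states that for $0<h\leqslant1$,
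\[
\sum_\zeta\operatorname{Re}\frac1{1+h-\zeta}\leqslant C\big(h^{-1}+\log C(\pi)\big).
\]
It follows from the Hadamard factorizations of $L(s,\pi)$ and $L(s,\pi\times\widetilde\pi)$, see \cite[Lemma 3.1]{ST}, whose proof is the same over $L$. Taking $h=1/\log P$ gives $\sum_\zeta(1+|z_\zeta|)^{-2}\leqslant C_\kappa$.

Hence $|s(\pi)|\leqslant C_\kappa$, and the zeros with $|z_\zeta|>R$ contribute at most $C_\kappa/R$. If $|s(\pi)|\geqslant\eta/4$, there must then be a zero with $|\zeta-1|\leqslant C_{\kappa,\eta}/\log Q$. By \eqref{e:tz}, this happens for at most $C_{\kappa,\eta}$ representations $\pi$.

For $\sigma\in\mathcal F$ we have $\lambda_\sigma(\wp^2)=\lambda_{\Ad\sigma}(\wp)$. So $\widehat\cA(\sigma)=s(\sigma)+\sum_\pi s(\pi)$, where $\pi$ runs over the constituents of $\Ad\sigma$. The characters among these belong to a fixed finite set of nontrivial characters, and they contribute $o(1)$ by the prime ideal theorem. The lemma now follows from (F3).
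\end{proof}

\subsection{Domination}\label{s:5.2}

\begin{prop}\label{p:dom}
Let $\kappa,\delta\in(0,1)$. There is $B\geqslant1$ such that for all large $Q$ there are a set $\cE$ of at most $B$ representations, and an operator $\cT$ on $L^2(Y)$, with the following properties. The operator $\cT$ is a scalar of modulus at most $B$ on $L^2(Y)_\sigma$ for $\sigma\in\cE$, and it vanishes on the other summands. For every $Q$-admissible $\Phi$, the function $\Psi=\cT|\Phi^*|$ satisfies
\begin{equation}\label{e:dom}
\Phi\Phi^*\leqslant Q^\kappa+\Psi\Psi^*+\Upsilon,\qquad\text{with }\Upsilon\geqslant0,\quad\tau(\Upsilon)\leqslant\delta .
\end{equation}
\end{prop}

\begin{proof}
Put $\eta=\delta^2/(3B_0+3)$ and $\cE=\{\sigma\in\mathcal F:|\widehat\cA(\sigma)|\geqslant\eta\}$. Let $\cT=\eta^{-1}\cA\Pi_\cE$, where $\Pi_\cE$ is the projection onto $\bigoplus_{\sigma\in\cE}L^2(Y)_\sigma$. Lemma \ref{l:exc} provides $B$.

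Let $\Upsilon$ be the positive part of $\Phi\Phi^*-Q^\kappa-\Psi\Psi^*$, and $E(y)$ the projection onto the range of $\Upsilon(y)$. Put $\Theta=E\Phi$ and $m=\langle\Phi,\Theta\rangle=\|\Theta\|^2\leqslant1$. Then
\[
\tau(\Upsilon)+Q^\kappa\tau(E)+\|E\Psi\|^2=m ,
\]
so it suffices to prove $m\leqslant\delta$. Since $|\Theta^*|=E|\Theta^*|$, we also have
\begin{equation}\label{e:small}
\tau(|\Theta|)=\tau(|\Theta^*|)\leqslant\tau(E)^{1/2}\leqslant Q^{-\kappa/2}.
\end{equation}

By \eqref{e:amp},
\[
m\leqslant\sum_\wp w_\wp\big(|\langle t_\wp\Phi,\Theta\rangle|+|\langle t_{\wp^2}\Phi,\Theta\rangle|\big).
\]
Apply \eqref{e:kato} to each translate of $\Phi$ at each point, and then apply Cauchy--Schwarz. Since all coefficients are positive, we get the key inequality
\begin{equation}\label{e:key}
m^2\leqslant\big\langle\cA|\Phi|,|\Theta|\big\rangle\,\big\langle\cA|\Phi^*|,|\Theta^*|\big\rangle .
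\end{equation}

Let $f$ be $|\Phi|$ or $|\Phi^*|$. It is invariant under the center of $D^\times_{\mathbb A}$. By \eqref{e:ay} we have $\|\nabla f\|\leqslant\sqrt2\,Q$. So by (F1), the part of $f$ in infinite-dimensional representations outside $\mathcal F$ has norm at most $C/Q$, and it contributes $O(P^2/Q)=o(1)$ to the corresponding factor in \eqref{e:key}.

Both normalizations in \eqref{e:adm} enter now. They give $\int_Yf^2\leqslant1$, so $\Pi_0f\leqslant C$ as an operator. By \eqref{e:small}, $\Pi_0f$ contributes $O(P^2Q^{-\kappa/2})=o(1)$.

Only $\mathcal F$ remains. The first factor in \eqref{e:key} is therefore at most $B_0+o(1)$. In the second factor, $\mathcal F\setminus\cE$ contributes at most $\eta$, and $\cE$ contributes at most
\[
\eta\,\big|\langle\Psi,|\Theta^*|\rangle\big|\leqslant\eta\,\|E\Psi\|\leqslant\eta .
\]
Thus $m^2\leqslant2\eta B_0+o(1)\leqslant\delta^2$ for large $Q$.
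\end{proof}

\section{Nonconcentration in the Spin Variable}\label{s:6}

In this section we prove Proposition \ref{p:nc}. In \S\,\ref{s:6.1}, we introduce a martingale along the $K$-orbits. In \S\,\ref{s:6.2}, we show that it produces little entropy at scales far from the spins in $\cE$. In \S\,\ref{s:6.3}, we sum over the scales.

\subsection{A martingale along the fibre}\label{s:6.1}

We may assume $\kappa<1$. Put $\varrho=R(\nu)(\Phi\Phi^*)$. Replacing $\Phi$ by $\Phi_\nu$, we may write $\varrho=\Phi\Phi^*$. Since $\nu$ has bounded density and $Y$ is compact, \eqref{e:adm} gives
\begin{equation}\label{e:m0}
\int_K\varrho(yk)\,dk\leqslant C .
\end{equation}

Give $K$ a bi-invariant metric, and let $d_K$ be its dimension. Choose nested finite Borel partitions $\mathcal Q_i$ of $K$, with $\mathcal Q_0=\{K\}$, whose cells have diameter at most $C2^{-i}$ and measure at least $c2^{-id_K}$. For instance, identify $\mathrm{SU}_2$ with the boundary of a cube and subdivide dyadically.

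We view a function $f$ on $Y$ as the function $f(yk)$ on $Y\times K$, and we extend $\tau$ accordingly. Let $\E_i$ be the conditional expectation on $\mathcal Q_i$ in the variable $k$. In both norms $\|\cdot\|$ and $\|\cdot\|_1$,
\begin{equation}\label{e:poin}
\|f-\E_if\|\leqslant C\sup_{|k|\leqslant C2^{-i}}\|R(k)f-f\| .
\end{equation}
Also, a nonnegative $\mathcal Q_i$-measurable $f$ satisfies $f\leqslant C^J\E_{i-J}f$ for $1\leqslant J\leqslant i$. Put
\[
m_i=\E_i\varrho,\qquad h_i=\tau\big(m_i\log(Q^\kappa+m_i)\big).
\]

We use two properties of the logarithm. It is operator monotone. And for $0\leqslant m\leqslant\alpha$ with $\alpha>0$, and $\xi\geqslant0$, monotonicity and Klein's inequality give
\begin{equation}\label{e:klein}
\Tr\big[m\big(\log(\alpha+\xi)-\log\alpha\big)\big]\leqslant\Tr\big[\alpha\big(\log(\alpha+\xi)-\log\alpha\big)\big]\leqslant\Tr\xi .
\end{equation}
Monotonicity already gives the trivial bound
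\begin{equation}\label{e:triv}
h_i\leqslant h_{i-J}+CJ .
\end{equation}

\subsection{Good scales}\label{s:6.2}

Fix $\delta\in(0,1)$, and take $B$, $\cE$ and $\cT$ from Proposition \ref{p:dom}. Fix an integer $J\geqslant B^2/\delta$. In this section the constants $C$ do not depend on $\delta$, $B$ or $J$. We call $i\geqslant J$ \emph{good} if no $\sigma\in\cE$ has $2^{i-2J}\leqslant\Lambda_\sigma\leqslant2^{i+J}$.

\begin{lemma}\label{l:good}
If $i$ is good, then $h_i\leqslant h_{i-J}+C\delta J$.
\end{lemma}

\begin{proof}
Choose a probability measure $\nu_i=\phi_i^2\,dk$ on $K$ with $\|\nabla\phi_i\|_{L^2}\leqslant C2^i$, and with $\phi_i^2\geqslant c2^{id_K}$ on the ball of radius $C2^{-i}$ around the identity. Then $m_i\leqslant CR(\nu_i)\varrho$.

Apply Proposition \ref{p:dom} to $\Phi_{\nu_i}$. By Lemma \ref{l:dil}, the resulting $\Psi$ has $\|\Psi\|\leqslant B$, and its $K$-derivatives have norm at most $CB2^i$. So its part with $\Lambda_\sigma>2^{i+J}$ has norm at most $CB2^{-J}$. Since $i$ is good, the remaining part $\Psi'$ has $\Lambda_\sigma<2^{i-2J}$. By \eqref{e:poin}, the function $\chi=\E_{i-J}\Psi'$ then satisfies
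\[
\|\Psi-\chi\|^2\leqslant CB^24^{-J}\leqslant C\delta .
\]
Now use $\Psi\Psi^*\leqslant2\chi\chi^*+2(\Psi-\chi)(\Psi-\chi)^*$ in \eqref{e:dom}, and apply $\E_i$. We obtain
\[
Q^\kappa+m_i\leqslant C_1(Q^\kappa+\chi\chi^*)+\Upsilon,
\]
where $1\leqslant C_1\leqslant C$, and $\Upsilon\geqslant0$ is $\mathcal Q_i$-measurable with $\tau(\Upsilon)\leqslant C\delta$.

Put
\[
\xi=C_1\chi\chi^*+\E_{i-J}\Upsilon,\qquad\alpha=C_1Q^\kappa+\xi,\qquad\Theta=\log(\alpha+\Upsilon)-\log\alpha .
\]
Then $\alpha$ is $\mathcal Q_{i-J}$-measurable and $\tau(\xi)\leqslant CB^2$. Since $\Upsilon\leqslant C^J\alpha$, we have $0\leqslant\Theta\leqslant CJ$. From $Q^\kappa+m_i\leqslant\alpha+\Upsilon$ we get
\[
h_i\leqslant\tau(m_i\log\alpha)+\tau(m_i\Theta)\leqslant\tau(m_{i-J}\log\alpha)+\tau(\alpha\Theta)+\tau(\Upsilon\Theta).
\]
By \eqref{e:klein}, the last two terms are at most $(1+CJ)\tau(\Upsilon)\leqslant C\delta J$. Finally, $\alpha\leqslant C_1(Q^\kappa+m_{i-J}+\xi)$, so \eqref{e:klein} gives
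\[
\tau(m_{i-J}\log\alpha)\leqslant\log C_1+h_{i-J}+\tau(\xi)\leqslant h_{i-J}+CB^2 .
\]
Since $B^2\leqslant\delta J$, the lemma follows.
\end{proof}

\subsection{Proof of nonconcentration}\label{s:6.3}

Let $I$ be the least multiple of $J$ with $2^I\geqslant Q^2$. At most $4B$ multiples of $J$ fail to be good. We use \eqref{e:triv} for those, Lemma \ref{l:good} for the others, and \eqref{e:m0} to bound $h_0$. This gives
\[
\tau\big(m_I\log(1+Q^{-\kappa}m_I)\big)=h_I-\tau(\varrho)\log Q^\kappa\leqslant C\delta\log Q+C(B+1)J .
\]
Hence $\tau((m_I-Q^{2\kappa})_+)\leqslant C\delta/\kappa+o(1)$.

By \eqref{e:poin} and \eqref{e:adm}, $\|\varrho-m_I\|_1\leqslant C2^{-I}Q=o(1)$. The functional $\tau(a_+)=\sup_{0\leqslant E\leqslant1}\tau(Ea)$ is $1$-Lipschitz for $\|\cdot\|_1$. So $\tau((\varrho-Q^{2\kappa})_+)\leqslant C\delta/\kappa+o(1)$. As $\delta$ and $\kappa$ are arbitrary, this proves Proposition \ref{p:nc}.\qed

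\section{The Ergodic Theorem}\label{s:7}

In this section we prove Theorem \ref{t:erg}, and $n_0=n$ throughout. In \S\,\ref{s:7.1}, we establish a large deviation bound. In \S\,\ref{s:7.2}, we show that almost invariance under a horocycle flow implies equidistribution. In \S\,\ref{s:7.3}, we treat the exceptional functions $\Psi$. In \S\,\ref{s:7.4}, we conclude.

\subsection{Large deviations}\label{s:7.1}

\begin{lemma}\label{l:ld}
Let $a$ be as in Theorem \ref{t:erg}. For all $T,\eta>0$,
\[
\tau\big(\mathbf 1(|M_Ta|\geqslant\eta)\big)\leqslant Ce^{-c\eta^2T},\qquad\tau\big((M_Ta)^2\big)\leqslant C/T .
\]
\end{lemma}

\begin{proof}
Suppose that $a=N_-b$, and put $\Sigma_t=\int_0^ta_{t'}\,dt'$. Then $a_t=e^{-t}N_-(b_t)$ and $\|N_-\Sigma_t\|_\infty\leqslant Ce^t$. For real $s$, integration by parts gives
\[
\frac d{dt}\tau(e^{s\Sigma_t})=s\,\tau(e^{s\Sigma_t}a_t)=-se^{-t}\,\tau\big(N_-(e^{s\Sigma_t})\,b_t\big).
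\]
By Duhamel's formula and H\"older's inequality for Schatten norms,
\[
\big|\tau\big(N_-(e^{s\Sigma_t})\,b_t\big)\big|\leqslant|s|\,\|N_-\Sigma_t\|_\infty\,\tau(e^{s\Sigma_t}).
\]
Hence $\tau(e^{s\Sigma_T})\leqslant Ce^{Cs^2T}$. Chebyshev's inequality gives the first bound, and integration in $\eta$ gives the second. For $a=N_+b$, reverse time.
\end{proof}

\subsection{Almost horocycle invariance}\label{s:7.2}

\begin{lemma}\label{l:horo}
Fix $\kappa,C_0>0$. Let $\Phi$ be $Q$-admissible. Suppose that, for one choice of sign and all test functions $f$,
\begin{equation}\label{e:horo}
|\langle(N_\pm f)\Phi,\Phi\rangle|\leqslant C_0Q^{-4\kappa}\|f\|_{C^1}.
\end{equation}
Then $\langle(f-\Pi_0f)\Phi,\Phi\rangle=o(1)$ whenever $\|f\|_{C^1}\leqslant C_0$.
\end{lemma}

\begin{proof}
We treat $N_-$, the other case being symmetric, and we may assume $\Pi_0f=0$. Put $\ell=\kappa\log Q$. With a smooth probability density $\chi$ on $[0,1]$, define
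\[
\bar f=\int\chi(x)\,R\big(\exp(e^\ell xN_-)\big)f\,dx .
\]
Since $\|R(\exp xN_-)f\|_{C^1}\leqslant C(1+x^2)$, \eqref{e:horo} gives $\langle(f-\bar f)\Phi,\Phi\rangle=O(Q^{-\kappa})$. By \eqref{e:mix}, $\|\bar f\|\leqslant CQ^{-\gamma\kappa/2}$.

Now consider
\[
\widetilde f=R(g_\ell)\bar f=\int\chi(x)\,R(\exp xN_-)f_\ell\,dx .
\]
This function is bounded in $C^1$. Indeed, $Hf_\ell$ and $N_+f_\ell$ are bounded, and an $N_-$-derivative of $f_\ell$ is removed by integrating by parts in $x$. The function $\widetilde\Phi=R(g_\ell)\Phi$ is $Q^C$-admissible, and $\langle\bar f\Phi,\Phi\rangle=\langle\widetilde f\widetilde\Phi,\widetilde\Phi\rangle$.

Let $\nu$ be a smooth probability measure on the $\beta$-neighborhood of the identity in $G$, and put $\varrho=R(\nu)(\widetilde\Phi\widetilde\Phi^*)$. Then $\langle\widetilde f\widetilde\Phi,\widetilde\Phi\rangle=\tau(\widetilde f\varrho)+O(\beta)$. By Proposition \ref{p:nc},
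\[
|\tau(\widetilde f\varrho)|\leqslant CQ^{\gamma\kappa/4}\|\widetilde f\|+C\,\tau\big((\varrho-Q^{\gamma\kappa/4})_+\big)=o(1).
\]
Finally, let $\beta\to0$.
\end{proof}

\subsection{Dispersion}\label{s:7.3}

The next proposition uses the Casimir equation through the following identity. Let $\phi$ be a matrix-valued smooth vector for $G$ with $\cC\phi=-\mu\phi$. Put $\psi=N_+\phi$ and $\mathcal D=H^2+H$. By \eqref{e:cas}, $N_-\psi=-\mu\phi-\mathcal D\phi$. Integrating by parts in $N_-$ and then in $N_+$, we get for every test function $f$
\begin{equation}\label{e:transport}
\langle(N_-f)\psi,\psi\rangle+\mu\langle(N_+f)\phi,\phi\rangle=\langle f\mathcal D\phi,\psi\rangle+\langle f\psi,\mathcal D\phi\rangle .
\end{equation}

\begin{prop}\label{p:disp}
Let $a$ and $T$ be as in Theorem \ref{t:erg}, and fix $C_0$. If $\Psi$ is $Q$-admissible and $\|H\Psi\|\leqslant C_0$, then $\|(M_Ta)\Psi\|=o(1)$.
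\end{prop}

\begin{proof}
First mollify $\Psi$ in $G$ at scale $Q^{-2}$, and then along $g_t$ at a fixed scale $\beta$. This changes $\Psi$ by $O(\beta C_0)+o(1)$ in norm. So we may assume that $\Psi$ is a smooth vector for $G$, with $\|H^j\Psi\|\leqslant C_\beta$ for $j\leqslant2$. Let $\cC\Psi=-\mu\Psi$ and $\Xi=(1+|\mu|)^{1/2}$.

Fix $J\geqslant1$ and $\kappa>0$. Put $e=M_Ja$ and $\Psi_t=R(g_{-t})\Psi$. Then
\begin{equation}\label{e:block}
\|(M_Ta)\Psi\|\leqslant\frac1T\int_0^T\|e\Psi_t\|\,dt+CJ/T .
\end{equation}

We split $\Psi_t$ according to its frequency along $N_+$. Let $\chi\in C_c^\infty(-2,2)$ satisfy $0\leqslant\chi\leqslant1$ and $\chi=1$ on $[-1,1]$. Define the multipliers
\[
p^{\mathrm{lo}}(\xi)=\chi(Q^{4\kappa}\xi/\Xi),\qquad p^{\mathrm{hi}}(\xi)=1-\chi(Q^{-4\kappa}\xi/\Xi),\qquad p^{\mathrm{mid}}=1-p^{\mathrm{lo}}-p^{\mathrm{hi}},
\]
and put $\Psi_t^\bullet=p^\bullet(-iN_+)\Psi_t$. These operators are contractions. They are also convolutions along $\exp(xN_+)$ with rapidly decreasing measures, at scales at most $Q^{4\kappa}$. So each $\Psi_t^\bullet$ is a smooth vector and is $Q^C$-admissible for $0\leqslant t\leqslant T$. Moreover, $[H,p(-iN_+)]=(\xi p')(-iN_+)$, so
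\begin{equation}\label{e:mult}
\|p(-iN_+)\Psi_t\|+\|\mathcal D\,p(-iN_+)\Psi_t\|\leqslant C_\beta\max_{j\leqslant2}\|(\xi\partial_\xi)^jp\|_\infty .
\end{equation}

\emph{Middle frequencies.} We have $\|\Psi_t^{\mathrm{mid}}\|=\|p^{\mathrm{mid}}(-ie^tN_+)\Psi\|$, and $p^{\mathrm{mid}}$ is supported where $\Xi Q^{-4\kappa}\leqslant|\xi|\leqslant2\Xi Q^{4\kappa}$. By the spectral theorem,
\begin{equation}\label{e:mid}
\int_\R\|\Psi_t^{\mathrm{mid}}\|^2dt\leqslant8\kappa\log Q+1 .
\end{equation}

\emph{Low frequencies.} Take $\phi=\Psi_t^{\mathrm{lo}}$ and $\psi=N_+\phi$. Then $\|\psi\|\leqslant2\Xi Q^{-4\kappa}$, and $\|\mathcal D\phi\|\leqslant C_\beta$ by \eqref{e:mult}. If $|\mu|\leqslant1$, one integration by parts shows that $\phi$ satisfies \eqref{e:horo} for $N_+$. If $|\mu|\geqslant1$, the same follows on dividing \eqref{e:transport} by $\mu$.

\emph{High frequencies.} Take $\psi=\Psi_t^{\mathrm{hi}}$ and $\phi=p(-iN_+)\Psi_t$, where $p(\xi)=p^{\mathrm{hi}}(\xi)/(i\xi)$. The inverse Fourier transform of $p$ is bounded and rapidly decreasing, so $\phi$ is a smooth vector, and $\psi=N_+\phi$. By \eqref{e:mult}, $\|\phi\|+\|\mathcal D\phi\|\leqslant C_\beta Q^{-4\kappa}/\Xi$. So \eqref{e:transport} shows that $\psi$ satisfies \eqref{e:horo} for $N_-$.

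We can therefore apply Lemma \ref{l:horo}, with $f=e^2$, to both $\Psi_t^{\mathrm{lo}}$ and $\Psi_t^{\mathrm{hi}}$. For either of them, uniformly in $t\in[0,T]$,
\[
\|e\Psi_t^\bullet\|^2=\big\langle\Pi_0(e^2)\Psi_t^\bullet,\Psi_t^\bullet\big\rangle+o(1)\leqslant C\tau(e^2)+o(1)\leqslant C/J+o(1).
\]
Here we used $\int\Psi_t^\bullet\Psi_t^{\bullet*}\leqslant1$ and Lemma \ref{l:ld}. Together with \eqref{e:block} and \eqref{e:mid}, this gives
\[
\|(M_Ta)\Psi\|\leqslant CJ^{-1/2}+C(\kappa/\theta)^{1/2}+o(1).
\]
Let $J\to\infty$ and $\kappa\to0$, and finally let $\beta\to0$.
\end{proof}

\subsection{Proof of the ergodic theorem}\label{s:7.4}

Let $\nu=\phi(t)^2dt$ be a fixed probability measure on $\{g_t:0\leqslant t\leqslant1\}$, with $\phi\in C_c^\infty(0,1)$. Replacing $\Phi$ by $\Phi_\nu$ changes $\|(M_Ta)\Phi\|^2$ by $O(1/T)$. So by Lemma \ref{l:dil} we may assume $\|H|\Phi^*|\|\leqslant C$.

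Fix $\eta,\delta\in(0,1)$, and put $E=\mathbf 1(|M_Ta|\geqslant\eta)$. By Lemma \ref{l:ld}, there is $\kappa=\kappa(\eta,\theta)\in(0,1)$ such that $Q^\kappa\tau(E)=o(1)$. Proposition \ref{p:dom} then gives
\[
\|(M_Ta)\Phi\|^2\leqslant\eta^2+C\tau(E\Phi\Phi^*)\leqslant\eta^2+C\delta+C\eta^{-2}\|(M_Ta)\Psi\|^2+o(1).
\]
The function $\Psi=\cT|\Phi^*|$ is a sum of at most $B$ components $\Psi_\sigma$. Since $|\Phi^*|$ is Hermitian with $\int|\Phi^*|^2\leqslant1$, and by \eqref{e:ay}, each $B^{-1}\Psi_\sigma$ is $CQ$-admissible. Also $\|HB^{-1}\Psi_\sigma\|\leqslant C$. As $B$ does not depend on $Q$, Proposition \ref{p:disp} gives $\|(M_Ta)\Psi\|=o(1)$. Since $\eta$ and $\delta$ are arbitrary, Theorem \ref{t:erg} follows.\qed

\begin{thebibliography}{99}

\bibitem{An} N.~Anantharaman, Entropy and the localization of eigenfunctions, \emph{Ann. of Math.} 168 (2008), 435--475.

\bibitem{AY} H.~Araki and S.~Yamagami, An inequality for Hilbert--Schmidt norm, \emph{Comm. Math. Phys.} 81 (1981), 89--96.

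\bibitem{BMR} S.~Ben Ovadia, Q.~Ma and F.~Rodriguez Hertz, Mixed quantization and partial hyperbolicity, arXiv:2409.13660.

\bibitem{BG} J.~Bolte and R.~Glaser, Quantum ergodicity for Pauli Hamiltonians with spin $1/2$, \emph{Nonlinearity} 13 (2000), 1987--2003.

\bibitem{BL} J.~Bourgain and E.~Lindenstrauss, Entropy of quantum limits, \emph{Comm. Math. Phys.} 233 (2003), 153--171.

\bibitem{Ch} C.~Chevalley, Deux th\'eor\`emes d'arithm\'etique, \emph{J. Math. Soc. Japan} 3 (1951), 36--44.

\bibitem{CHH} M.~Cowling, U.~Haagerup and R.~Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988), 97--110.

\bibitem{De} J.~M.~Deutsch, Quantum statistical mechanics in a closed system, \emph{Phys. Rev. A} 43 (1991), 2046--2049.

\bibitem{DLL} A.~Dymarsky, N.~Lashkari and H.~Liu, Subsystem eigenstate thermalization hypothesis, \emph{Phys. Rev. E} 97 (2018), 012140.

\bibitem{Eff} Effective quantum unique ergodicity on the modular surface, preprint, arXiv:2612.22318.

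\bibitem{GJ} S.~Gelbart and H.~Jacquet, A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 11 (1978), 471--542.

\bibitem{Ho} M.~Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014), 773--822.

\bibitem{IS} H.~Iwaniec and P.~Sarnak, $L^\infty$ norms of eigenfunctions of arithmetic surfaces, \emph{Ann. of Math.} 141 (1995), 301--320.

\bibitem{JL} H.~Jacquet and R.~P.~Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{Li01} E.~Lindenstrauss, On quantum unique ergodicity for $\Gamma\backslash\mathbb H\times\mathbb H$, \emph{Int. Math. Res. Not.} (2001), 913--933.

\bibitem{Li06} E.~Lindenstrauss, Invariant measures and arithmetic quantum unique ergodicity, \emph{Ann. of Math.} 163 (2006), 165--219.

\bibitem{LRS} W.~Luo, Z.~Rudnick and P.~Sarnak, On the generalized Ramanujan conjecture for $\mathrm{GL}(n)$, \emph{Proc. Sympos. Pure Math.} 66, Part 2 (1999), 301--310.

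\bibitem{LP} F.~Lust-Piquard and G.~Pisier, Non commutative Khintchine and Paley inequalities, \emph{Ark. Mat.} 29 (1991), 241--260.

\bibitem{MM} M.~Ma and Q.~Ma, Semiclassical analysis, geometric representation and quantum ergodicity, \emph{Comm. Math. Phys.} 405 (2024), 259.

\bibitem{Ma} Q.~Ma, Arithmetic uniform ergodicity for flat vector bundles, arXiv:2411.12302.

\bibitem{Pa} D.~N.~Page, Average entropy of a subsystem, \emph{Phys. Rev. Lett.} 71 (1993), 1291--1294.

\bibitem{PS} R.~T.~Powers and E.~St{\o}rmer, Free states of the canonical anticommutation relations, \emph{Comm. Math. Phys.} 16 (1970), 1--33.

\bibitem{Ra} D.~Ramakrishnan, Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$, \emph{Ann. of Math.} 152 (2000), 45--111.

\bibitem{RS} Z.~Rudnick and P.~Sarnak, The behaviour of eigenstates of arithmetic hyperbolic manifolds, \emph{Comm. Math. Phys.} 161 (1994), 195--213.

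\bibitem{SS} Z.~Shem-Tov and L.~Silberman, Arithmetic quantum unique ergodicity for products of hyperbolic 2- and 3-spaces, \emph{J. Anal. Math.} 158 (2026), 413--448.

\bibitem{Sh} A.~I.~Shnirelman, Ergodic properties of eigenfunctions, \emph{Uspehi Mat. Nauk} 29 (1974), 181--182.

\bibitem{So} K.~Soundararajan, Quantum unique ergodicity for $\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$, \emph{Ann. of Math.} 172 (2010), 1529--1538.

\bibitem{ST} K.~Soundararajan and J.~Thorner, Weak subconvexity without a Ramanujan hypothesis, \emph{Duke Math. J.} 168 (2019), 1231--1268.

\bibitem{Sr} M.~Srednicki, Chaos and quantum thermalization, \emph{Phys. Rev. E} 50 (1994), 888--901.

\bibitem{TZ} J.~Thorner and A.~Zaman, An unconditional $\mathrm{GL}_n$ large sieve, \emph{Adv. Math.} 378 (2021), 107529.

\bibitem{Wo} S.~A.~Wolpert, Semiclassical limits for the hyperbolic plane, \emph{Duke Math. J.} 108 (2001), 449--509.

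\bibitem{Ze} S.~Zelditch, Uniform distribution of eigenfunctions on compact hyperbolic surfaces, \emph{Duke Math. J.} 55 (1987), 919--941.

\bibitem{Zenz} P.~Zenz, Effective quantum unique ergodicity for Hecke--Maass cusp forms, arXiv:2612.24668.

\end{thebibliography}
\end{document}
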